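# Highly connected matroids in minor-closed classes, and Frank's join theorem

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a highly connected matroid over a finite field, with a large clique minor and no large projective geometry minor, is a bounded-rank perturbation of a frame matroid. Geelen, Gerards and Whittle announced this statement in 2013 without proof. We deduce that Frank's min–max theorem on joins and ear decompositions holds up to a constant factor in a minor-closed class of binary matroids if and only if the class is proper.

## 1. Results

A *join* of a matroid meets every circuit $C$ in at most $|C|/2$ elements. Let $\mu(M)$ be the largest size of a join. For connected $M\not\cong U_{1,1}$, put $\eta(M)=(r(M)+\varphi(M))/2$, where $\varphi(M)$ is the least number of even lobes in an ear decomposition.

Frank [4] proved that $\mu=\eta$ for graphic matroids. Bai, Bérczi and Nalam [1] asked how much of this survives beyond graphs. They proved $\mu\le\eta\le r$ for binary matroids. Using Seymour's decomposition theorem, they also proved $\eta\le6\mu-2$ for regular matroids of positive rank.

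To treat arbitrary minor-closed classes, we prove a structure theorem for them. A *frame matrix* has at most two nonzero entries in each column. A represented matroid is a *rank-$t$ perturbation* of another if they have generator matrices whose difference has rank at most $t$. Put $\lambda(X)=r(X)+r(E-X)-r(E)$. A matroid is *vertically $k$-connected* if $\lambda(X)<k-1$ implies that $X$ or $E-X$ is spanning.

Fix a finite field $\mathbb F$ of order $q$ and characteristic $p$, and an integer $m$. All constants may depend on $q$ and $m$. Call an $\mathbb F$-represented matroid *admissible* if it has no $\mathrm{PG}(m-1,p)$-minor.

**Theorem 1.** There are $k,n,t$ such that every admissible vertically $k$-connected matroid with an $M(K_n)$-minor is a rank-$t$ perturbation of a matroid represented by a frame matrix.

**Corollary 2.** There are $k,t$ such that, for every admissible $k$-connected matroid $M$, either $M$ or $M^*$ is a rank-$t$ perturbation of a matroid represented by a frame matrix.

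Let $\operatorname{cr}(M)$ be the least $s$ such that every vector in the span of $M$ is a combination of at most $s$ elements. This is the covering radius of the cycle space. For binary matroids it equals $\mu(M)$; see [1].

**Theorem 3.** There is $c$ such that $r(M)\le c\operatorname{cr}(M)$ for every admissible $M$. Consequently, a minor-closed class of binary matroids satisfies $\mu\le\eta\le c\mu$ for some constant $c$ if and only if it is not the class of all binary matroids.

**Previous work.** Theorem 1 is part of [6, Theorem 3.3], which Geelen, Gerards and Whittle announced as a consequence of their matroid minors project. To my knowledge, no proof has appeared. Grace and van Zwam [11] disproved other parts of that announcement, including the variant in which only $M^*$ is vertically $k$-connected, and proposed corrected statements as conjectures. Geelen and Nelson [9] proved a structure theorem for matroids with a *spanning* clique.

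For Theorem 3, the regular case is in [1]. For general admissible matroids, the growth rate theorem and sphere covering give only $\operatorname{cr}(M)=\Omega(r/\log r)$. We do not optimize constants, and we do not treat the subfield and template statements of [6].

**Method.** The main new tool is an Erdős–Pósa type theorem for circuits through three terminals (Theorem 5), proved by exchanging ears. Section 4 applies it to matroids containing a subdivided clique. Section 6 shows that a subdivided clique appears after contracting boundedly many elements. The exchanges imitate the usual rerouting of paths in graphs, and Lemma 7 is in the spirit of the "stacks" of Geelen and Nelson.

## 2. Conventions and cited results

We regard a represented matroid as a finite family $E$ of vectors, in an ambient space that may be enlarged. We write $\langle X\rangle$ for the span of $X$. For standard facts see [12].

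The *value* of $x\in\mathbb F^E$ is $\partial x=\sum_e x_e e$. We call $x$ a *cycle modulo $U$* if $\partial x\in\langle U\rangle$. A *circuit* is a nonzero cycle of minimal support, and we identify it with its support. Every cycle is a combination of circuits in its support. The following terms refer to a fixed $U$.

- The *nullity* of $X$ is the dimension of the space of cycles in $X$.
- An *ear* of $X$ is a circuit modulo $U\cup X$ that is disjoint from $X$. Adding an ear raises the nullity by one.
- A *theta* is a connected set of nullity two. It has at least three circuits, and any two of them span its cycles. In a connected matroid, a circuit and any further element lie in a common theta.
- A *packing* is a family of disjoint circuits that span all cycles in their union.

Two matroids on the same ground set are *$t$-close* if the intersection of their cycle spaces has codimension at most $t$ in each. Equivalently, each is a rank-$t$ perturbation of the other. Closeness is preserved by duality and by taking corresponding minors. It changes $r(X)$ and $r(E)-r(E-X)$ by at most $t$, and $\lambda(X)$ by at most $3t$. For a linear map $\Delta$ on $\mathbb F^E$, we write $E+\Delta$ for the family with value map $\partial+\Delta$.

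A set of *terminals* is an independent set $K$ of vectors, not necessarily in $E$. The *weight* of a vector in $\langle K\rangle$ is its number of nonzero coordinates. The weight of a cycle modulo $K$ is the weight of its value.

The pair $(E,K)$ is *coupled* if every circuit modulo $K$ has weight at most two. Equivalently, no circuit of the matroid $E\cup K$ contains three terminals. This property passes to subsets of $E$ and of $K$. A *bridge* is a connected component of $E$ modulo $K$. Its *attachments* are the terminals that occur in the values of its cycles.

Besides the theorems of Menger and Mader, matroid intersection and the sunflower lemma, we use the following.

**(A)** [8, 10] An admissible matroid of rank $r$ has $O(r^2)$ points. An $\mathbb F$-representable matroid of rank $r$ with no $M(K_n)$-minor has $O_n(r)$ points.

**(B)** (Tutte's linking theorem, in the form given in [5].) For disjoint sets $X,Y$, put $\kappa(X,Y)=\min\{\lambda(A):X\subseteq A\subseteq E-Y\}$. Some minor on $X\cup Y$ has $\lambda(X)=\kappa(X,Y)$ and has the original restrictions to $X$ and $Y$.

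**(C)** (The triples theorem of Geelen, Gerards and Whittle [7].) If $(E,K)$ is coupled and $|K|\ge4$, then there is an independent set $V\supseteq K$ such that $(E,V)$ is coupled and each of its bridges has at most three attachments. Such a pair is called a *patchwork*.

**(D)** [3] For each $n$, every cosimple $\mathbb F$-representable matroid of sufficiently large girth has an $M(K_n)$- or $M(K_n)^*$-minor.

## 3. Circuits through three terminals

The *code* of $I\subseteq E$ is $Z(I)=\langle I\rangle\cap\langle K\rangle$. Its *distance* is the least weight of a nonzero vector, and its *support* is the union of the supports of its vectors.

A *point* of a family of vectors is a parallel class of nonzero vectors. It is *dependent* if the other points span it. Let $\nu(I)$ be the number of dependent points of $K$ modulo $I$, and put $\nu(E,K)=\max_I\nu(I)$. If $Z(I)$ has distance at least three, then $\nu(I)$ is the size of its support.

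**Lemma 4.** If $I$ is independent and $e$ lies in a cycle of $I$ of weight at most two, then $\nu(I-e)\ge\nu(I)$. Hence every $I$ contains an independent set $I'$ whose code has distance at least three and satisfies $\nu(I')\ge\nu(I)$.

*Proof.* We obtain $K/I$ from $K/(I-e)$ by factoring out a vector $y$ spanned by at most two points. Consider a point of the quotient whose preimages are all coloops. Either it has one preimage, which is not involved in $y$, or its preimages are the two points involved in $y$. In both cases it is a coloop. ∎

**Theorem 5.** For every $h$ there is $t$ with the following property. If $\nu(E,K)<h$, then $(E+\Delta,K')$ is coupled for some $\Delta$ of rank at most $t$ and some $K'\subseteq K$ with $|K-K'|<h$.

*Proof.* Put $\nu=\nu(E,K)$. We may assume $\nu>0$. Choose an independent set $C_0$ whose code has distance at least three and support $S$ of size $\nu$.

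For each $s\in S$, add five new independent terminals $s^i$ and five elements $s^i-s$. Then remove $S$ from $K$. This does not increase $\nu$, because after any contraction $s^i$ either equals $s$ or is a coloop among the terminals. We call the new pair $(E,K)$. It suffices to make it coupled by a perturbation of bounded rank.

**Step 1: hubs.** Let $W$ be a subspace with $W\cap\langle K\rangle=0$. A cycle modulo $W+\langle K\rangle$ has value $w+u$ with $w\in W$ and $u\in\langle K\rangle$. We call $w$ its *label*, and its weight and terminals are those of $u$. A *leg* is a circuit of weight one, scaled so that $u$ is a terminal.

A *hub* consists of an independent set $C\subseteq E$, such a subspace $W\supseteq C$, and a packing $\mathcal F$ of $5\nu$ legs with distinct terminals. In $T=W/\langle C\rangle$, the labels must represent a spanning set of $\nu$ dependent points, five times each. We call these points *ports*.

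The new elements form a hub with $C=C_0$ and $W=\langle C_0\cup S\rangle$. Choose a hub with $|C|$ minimum, and work modulo $W+\langle K\rangle$. Contracting a leg makes its terminal the negative of its label. Therefore:

> **(1)** Modulo any subset of $C$, the labels of a packing of legs with distinct terminals have at most $\nu$ dependent points.

Minimality gives a second fact.

> **(2)** For $c\in C$ and $P\in\mathcal F$, the set $C-c$ and the labels of $\mathcal F-P$ together span $c$.

Otherwise their span $W'$ satisfies $W=W'\oplus\langle c\rangle$. Adding a multiple of $c$ to $P$ puts its label in $W'$, and gives a hub on $C-c$.

**Step 2: all circuits are clean.** Call a cycle *clean* if it has weight at most one, or has weight two and its label is zero in $T$. If a terminal cancels in the sum of two clean cycles, then the sum is clean.

Let $X$ be the union of the legs in $\mathcal F$. Suppose there is an unclean circuit $\Omega$, and choose it with $|\Omega-X|$ minimum. Let $K_1$ be its set of terminals if it has at most four, and any three of them otherwise. For each port choose a leg whose terminal is outside $K_1$. Let $X'$ be the union of the chosen legs.

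Call an ear $\Pi\subseteq X'$ of $\Omega$ *extra* if $\Omega\cup\Pi$ contains no member of $\mathcal F$. For an extra ear, no nonzero cycle of $\Omega\cup\Pi$ lies in $X$. So two elements of $\Omega-X$ give independent coordinates on its two-dimensional cycle space. The circuits avoiding one or the other of these elements are clean, by the choice of $\Omega$, and they span $\Omega$. No terminal cancels in this combination. Hence $\Omega$ has weight at most four, and all cycles in $\Omega\cup\Pi$ have their terminals in $K_1$.

Suppose an extra ear $\Pi$ meets a chosen leg $P$ in $e$. Modulo $\Omega$, subtract a multiple of $\Pi$ from $P$ to cancel $e$. The result is a combination of ears in $(P\cup\Pi)-e$. These are all extra, since an ear that is not extra has the form $P'-\Omega$ with $P'\in\mathcal F$. Thus the terminal of $P$ lies in $K_1$, a contradiction.

So there are no extra ears, and $\Omega$ and the chosen legs span all cycles in $\Omega\cup X'$. Contract $C\cup\Omega\cup X'$. The terminals of the chosen legs become the ports. The relation given by $\Omega$ involves either at least three further terminals, or two further terminals and a nonzero vector of $T$. This gives at least $\nu+2$ dependent points, a contradiction.

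**Step 3: a large linking gives many legs.** Let $\rho$ be large in terms of $\nu$. Apply matroid intersection to $E/W$ and $E/K$. Either there is a partition $(E_1,E_2)$ of $E$ with
$$\dim\big((W+\langle E_1\rangle)\cap\langle K\cup E_2\rangle\big)<\rho,\tag{3}$$
or there is a set $J$ of nullity at least $\rho$ that is independent both modulo $W$ and modulo $K$. We rule out the second alternative.

Keeping $C$ and $W$, choose $\mathcal F$ so that $|X-J|$ is minimum. Call a terminal *fresh* if $\mathcal F$ does not use it. Call an ear $\Pi\subseteq J$ of $X$ fresh if a cycle in $X\cup\Pi$ has a fresh terminal $u$. We claim that every fresh ear is a leg.

Take a circuit $\Omega$ with $\Pi\subseteq\Omega\subseteq X\cup\Pi$. Suppose it meets a leg $P\in\mathcal F$ with terminal $v$. Then $\Omega\cup P$ is a theta. Its circuits other than $P$ are clean, involve $u$, and differ by multiples of $P$. So there are exactly two of them. One has terminals $u,v$, and we take it to be $\Omega$. The other is a leg $P'$ with terminal $u$ and the same port as $P$, and it avoids $P\cap\Omega$.

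This description also shows that $\Omega$ meets no second leg. We may therefore replace $P$ by $P'$ in $\mathcal F$, and minimality gives $P\cap\Omega\subseteq J$.

Thus $\Omega\subseteq J$ whether or not it meets a leg, so its label is nonzero. Suppose $\Omega$ has weight two. Then its label lies in $\langle C\rangle$ and involves some $c\in C$. Discard the leg, if any, that shares a terminal with $\Omega$. Contract $C-c$, $\Omega$ and the other legs. The two terminals of $\Omega$ now span $c$, and by (2) so do the remaining labels. Hence these two terminals, and a point above each port, are dependent points. This contradicts the definition of $\nu$ and proves the claim.

Distinct fresh ears have distinct terminals, because $J$ is independent modulo $W$. If a fresh ear lay in a theta of $J-X$ modulo $X$, that theta would contain two fresh ears, and hence a third ear with two fresh terminals. So every fresh ear is a component of $J-X$ modulo $X$.

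The fresh ears therefore form a packing together with $\mathcal F$. Their labels are independent. There are at least $\rho-5\nu$ of them, since the values of the cycles of $J$ have rank at least $\rho-5\nu$ on the fresh terminals.

**Step 4: many legs are impossible.** By pigeonhole, many of the new legs have labels $w_i$ with the same image $\tau$ in $T$. These labels are distinct members of a coset of $\langle C\rangle\cong\mathbb F^C$. Fix coordinates on this coset.

Suppose some coordinate $c$ takes two values at least five times each. Modulo $C-c$ we get two labels $w,w'$, with five legs each, whose span contains $c$. Consider them together with the labels of $\mathcal F$. Every old label above a port not parallel to $\tau$ is a dependent point. If $\tau$ represents a port, then the other ports span it, so at least one of $w,w'$ is also a dependent point. By (1), there is exactly one dependent point above each port and there are no others. Each has five legs, so we have a hub on $C-c$, a contradiction.

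Otherwise, let $w$ have the most frequent value in every coordinate. Each coordinate is nonzero in fewer than $5q$ of the vectors $w_i-w$. Pick a nonzero coordinate $c_i$ of each nonzero $w_i-w$. The digraph with an arc $i\to j$ whenever $(w_j-w)(c_i)\ne0$ has bounded outdegree. So we can select $r=6\nu+5$ indices such that $(w_j-w)(c_i)\ne0$ exactly when $i=j$.

Contract $C-\{c_1,\dots,c_{r-1}\}$. The selected labels become $w$ and $w+\alpha_ic_i$ for $i<r$, with $\alpha_i\neq0$. They have rank at least $r-1$. So at least $\nu+2$ of the labels $w+\alpha_ic_i$ are nonzero and parallel to no other selected or old label. By (2), the old labels span a combination of $c_1,\dots,c_{r-1}$ that involves $c_i$. Each of these $\nu+2$ points is therefore dependent, contradicting (1).

**Step 5: the perturbation.** Thus (3) holds. Put $A=W+\langle E_1\rangle$ and $B=\langle K\cup E_2\rangle$. To $E_2$ apply a projection of $B$ that fixes $K$ and has kernel $W\cap B$. To $E_1$ apply an injection that fixes a complement of $A\cap B$ in $A$ and sends $A\cap B$ into new dimensions.

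This perturbation has rank at most $2\rho$. Every circuit modulo $K$ now lies in $E_1$ and has value zero, or lies in $E_2$ and has weight at most two by Step 2. ∎

## 4. Matroids with a subdivided clique

A *subdivided clique* on the terminals $K$ is a packing modulo $K$ of circuits $P_{uv}$ with values $u-v$, one for each pair of terminals. We call these circuits *paths*. Up to scaling, this is a restriction represented by a subdivision of a complete graph. The *ends* of a circuit of weight two are its two terminals.

The next lemma shows that a large code can be obtained without disturbing much of a given packing.

**Lemma 6.** Let $\mathcal P$ be a packing of circuits of weight two modulo $K$, and fix $f_P\in P$ for each $P\in\mathcal P$. Let $B$ be a basis of $E$ modulo $K$ that contains every $P-f_P$. Suppose that $h\ge3$, that all fundamental circuits of $B$ have weight less than $h$, and that $\nu(E,K)\ge h$. Then there are $I\subseteq E$ and $S\subseteq K$ with $|S|\le4h$ such that:

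1. $Z(I)$ has distance at least three, and its support is a subset of $S$ of size at least $h$;
2. $I$ contains $P-f_P$ unless both ends of $P$ lie in $S$;
3. $B\subseteq\langle I\cup S\rangle$.

*Proof.* A *witness* is an independent set $X$ whose code has distance at least three and support of size at least $h$. Suppose that adding an ear $\Pi$ enlarges the support. Then $X\cup\Pi$ is independent and $\nu(X\cup\Pi)\ge h$. Lemma 4 gives:

> **(4)** Either $X\cup\Pi$ is a witness, or it has a nonzero cycle of weight at most two, and deleting any element of that cycle leaves a set containing a witness.

Put $F=\{f_P:P\in\mathcal P\}$. Choose a witness $X$ that first minimizes $|X-(B\cup F)|$, then minimizes $|X\cap F|$, and then maximizes $\dim Z(X)$. Let $S$ be the support of its code.

We claim that $|S|<2h$. If $\dim Z(X)\ge2$, two elements of $X-B$ give independent coordinates on the cycles of $X$. Their kernels span the cycle space, so deleting one of the two elements retains half the support. By minimality, $|S|<2h$. If $\dim Z(X)=1$ and $|S|\ge2h$, the circuit in $X$ is not fundamental, so it has an ear in $B$. Add that ear and argue in the same way. We get a circuit of weight at least $h$ whose elements outside $B$ form a proper subset of $X-B$, a contradiction.

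By (4) and the choice of $X$, no ear in $B$ enlarges the support. Hence
$$\text{every cycle in }X\cup B\text{ has its value in }\langle S\rangle.\tag{5}$$

We now enlarge $X$ and $S$, keeping (5) and the value of $|X-(B\cup F)|$. Let $Y$ be the union of the sets $P-f_P$ over those $P$ with an end outside $S$. Suppose $X$ has an ear in $Y$, and let it meet $P$ in $c$. By (5), $f_P\notin X$. Eliminating $c$ between this ear and $P$ gives an ear $\Pi$ with $f_P\in\Pi\subseteq B+f_P-c$. This ear enlarges the support.

A nonzero cycle of weight at most two in $X\cup\Pi$ would contain $f_P$ but not $c$. It would not be a combination of members of $\mathcal P$, so it would have an element outside $B\cup F$. By (4) and minimality, this is impossible. So $X\cup\Pi$ is a witness. Replace $X$ by it, and add the ends of $P$ to $S$.

Each round increases $\dim Z(X)$. This dimension never exceeds $h$, since otherwise we could delete an element outside $B\cup F$ and keep a witness. So the process stops with $|S|\le4h$. Obtain $I$ from $X\cup Y$ by adding a maximal subset of $B$ that creates no new cycle. Property 3 follows from (5). ∎

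A *gate code* has a basis $z_1,\dots,z_g$ and disjoint triples $T_1,\dots,T_g$ of terminals, such that $z_i$ is nonzero at each member of $T_i$ and vanishes on $T_j$ for $j>i$.

**Lemma 7.** For every $a$ there is $g=g(a)$ with the following property. Let $Z$ be a gate code of dimension $g$, with $|K|\ge4g$. Then the vectors $u-v$ in $\langle K\rangle/Z$, for $u,v\in K$, do not form a minor of a matroid that is $a$-close to an admissible one.

*Proof.* By (A), a minor of rank at most $r$ of such a matroid has $O_a(r^2)$ distinct vectors. Choose $r$ so that $g=2^{r-1}$ exceeds this bound.

We define a linear map $\psi:\langle K\rangle\to\mathbb F^r$ that vanishes on $Z$. Map the terminals outside the triples onto the standard basis $e_1,\dots,e_r$. Process the triples in order, and let $A$ be the set of values assigned so far. Give two members of $T_i$ values $x,y\in A$. The equation $\psi(z_i)=0$ forces the third value to be $\alpha x+\beta y+\tau$, with $\alpha\beta\ne0$. Choose $x,y$ so that this value is new, if possible.

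If it is not possible, then $\alpha A+\beta e_j+\tau=A$ for every $j$. So $\alpha A$ is invariant under $r-1$ independent translations, and $|A|\ge g$. In either case $\psi$ takes at least $g$ values on $K$.

The kernel of $\psi$ is spanned by $Z$ and the differences $u-v$ with $\psi(u)=\psi(v)$. Contracting these differences gives a minor of rank at most $r$ with at least $g$ distinct vectors. ∎

**Theorem 8.** For every function $f$ there are $n_0,t_0$ with the following property. Let $E$ be admissible and have a subdivided clique on a set $K_0$ of $n_0$ terminals. Then there are $t\le t_0$, a map $\Delta$ of rank at most $t$, and $K'\subseteq K_0$ with $|K'|\ge f(t)$, such that $(E+\Delta,K')$ is coupled.

*Proof.* An *$(a,b)$-seed of order $R$* consists of the following.

- A set $K\subseteq K_0$ with $|K|\ge R$, and vectors $\ell_1,\dots,\ell_a$ that are independent modulo $K$. Let $L$ be their span.
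- A packing modulo $L+\langle K\rangle$, whose members we call paths. It consists of a subdivided clique on $K$ and, for each $i$, of $R$ *labelled* paths with values $\ell_i+w$. The $aR$ vectors $w$ have weight two and disjoint supports.
- A set $I$ that contains all but one element of each path, and whose code in $E/L$ has dimension $b$ and distance at least $R$.

The hypothesis provides a $(0,0)$-seed. We use two operations on seeds.

*Deleting* a terminal discards its paths and restricts the code to the vectors that vanish there.

*Repairing* a set $S$ applies when the condition on $I$ may fail for paths with both ends in $S$. Discard those paths. For each pair $u,v\in S$, choose its own terminal $w\notin S$. Use $P_{uw}\cup P_{wv}$ as the new $P_{uv}$, add $P_{uw}$ to $I$, and remove $w$ and its other paths. The effect on the code is to add coordinate $w$ to coordinate $u$.

**The parameters are bounded.** A seed of large order has $a<g(0)$. Otherwise, contracting two labelled paths for each $\ell_i$ gives relations of weight four with disjoint supports, contrary to Lemma 7.

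Also $b=g(a)$ is impossible at large order. In a code of large distance, three coordinates agree as nonzero linear functionals. Take them as the last triple and repeat in their kernel. This shows that the code is a gate code.

By backward lexicographic induction on $(a,b)$, we show that a seed of sufficiently large order implies the conclusion, with $t$ bounded. Let $R'$ be an order that suffices for both $(a,b+1)$ and $(a+1,0)$. Choose $h$ large in terms of $R'$, and then $R$ large in terms of $h$ and $f$. Take an $(a,b)$-seed of order $R$ with code $Z$, and work in $E/L$. The number of terminals and labelled paths lost below is bounded in terms of $h$.

**Applying Theorem 5.** Let $f_P$ be the element of the path $P$ that $I$ omits. Extend the union of the sets $P-f_P$ to a basis of $I$ modulo $K$, and then to a basis $B$ of $E$ modulo $K$. Define $\bar e\in\langle K\rangle$ by $e-\bar e\in\langle B\rangle$. Choose $d_1,\dots,d_b\in I$ such that the $\bar d_i$ form a basis of $Z$.

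If some $\bar e$ has Hamming distance at least $R'$ from $Z$, then $B\cup\{d_1,\dots,d_b,e\}$ gives an $(a,b+1)$-seed of order $R'$. Otherwise, subtract a combination of the $d_i$ from each element, so that all fundamental circuits have weight less than $R'$. Leave $B$ and the paths unchanged. The result $\hat E$ is a rank-$(a+b)$ perturbation of $E$, where we realize the quotient by $L$ as a projection fixing $K$. If $\nu(\hat E,K)<h$, Theorem 5 gives the conclusion.

So apply Lemma 6 to $\hat E$. We get a set $S$ and a set with code $Z_1$. Add the $d_i$ to the latter set and return to $E/L$. By property 3, the resulting code is $Z_1\oplus Z'$, where $Z'$ agrees with $Z$ outside $S$. Let $I$ now be an independent subset with the same span that retains property 2.

Choose a basis $z_i$ of $Z_1$ in reduced echelon form. Thus $z_i$ has a *pivot* terminal at which the other basis vectors vanish. Adjust $Z'$ to vanish at the pivots. Let $x_i\in\mathbb F^I$ be the cycle with value $z_i$.

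**Case 1: some $z_i$ has weight at least $R'$.** Delete the other pivots. Repair the rest of $S$, using terminals outside the support of $z_i$. This gives an $(a,b+1)$-seed of order $R'$.

**Case 2: the $x_i$ meet sufficiently many paths, in terms of $h$.** For each such path $P$ with an end outside $S$, choose $e_P\in P$ in the support of some $x_i$. By pigeonhole, we find $qR'$ of these paths with the following properties:

- they form a matching, or a star of clique paths oriented from its centre;
- none of their leaves lies in $S$;
- the functionals $x\mapsto x(e_P)/P(e_P)$ on the cycles of $I$ all equal one functional $\phi$.

The sum $y$ of their values vanishes on $S$ and has weight at least $R'$. Replace each $e_P$ in $I$ by $f_P$. Each code vector $\partial x$ becomes $\partial x-\phi(x)y$. Some $z_i$ now has weight at least $R'$, and we finish as in Case 1.

**Case 3: neither case applies.** Enlarge $S$ to contain the ends of all paths met by the $x_i$, and repair it. The $x_i$ are now disjoint from all paths, and $I$ is still independent. Delete $b$ terminals outside $S$ to eliminate $Z'$.

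There are at least $h/R'$ vectors $z_i$, each of weight less than $R'$. The sunflower lemma gives a large index set $J$ on which $z_i=z+w_i$, where $z$ and the $w_i$ have pairwise disjoint supports. Whenever we shrink $J$, we delete the pivots outside it. At most one $w_i$ has weight one, since the distance is at least three. Fewer than $g=g(a)$ have weight at least three, by Lemma 7. So we may assume that all $w_i$ have weight two. Then $z\ne0$. Fix a terminal $v_0$ in its support.

Suppose that, for some element $e$, at least two of the numbers $x_i(e)$ with $i\in J$ differ from the most frequent one. Record $e$ and two such indices. Shrink $J$ to the indices that take the most frequent value, and repeat.

Suppose this happens $g$ times, and choose a remaining index $*$. Keep only the recorded indices and $*$, delete $v_0$, and remove the recorded elements $e_1,\dots,e_g$ from $I$. The cycles are now the combinations of the $x_i-x_*$ that vanish at every $e_j$. At $e_j$, the vector $x_i-x_*$ is nonzero for $i$ in pair $j$, and zero for $i$ in later pairs. So there is a basis whose $j$th member uses both indices of pair $j$ and no earlier pair. In reverse order, its values form a basis of a gate code. This contradicts Lemma 7.

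So the process stops while $J$ is still large. Let $x_0$ have the most frequent value in each coordinate. The vectors $y_i=x_i-x_0$ have disjoint supports, and we may assume that they are all nonzero. In $E$, the vector $\partial y_i-w_i$ is constant modulo $L$. By pigeonhole, we may assume that it equals a fixed vector $\ell_{a+1}$.

We claim that the old paths avoiding $v_0$, together with the $y_i$, give an $(a+1,0)$-seed on $K-v_0$. Let $x$ be supported in their union, with value $\beta\ell_{a+1}$ modulo $L+\langle K-v_0\rangle$. After subtracting old paths, we may assume $x\in\mathbb F^I$. Then $x+\beta x_0$ is a cycle modulo $L+\langle K\rangle$, so it equals some $\sum\gamma_ix_i$. The coordinate $v_0$ gives $\sum\gamma_i=\beta$. Hence $x=\sum\gamma_iy_i$, which is the packing property. Taking $x=0$ forces $\beta=0$, which is the required independence of $\ell_{a+1}$. ∎

## 5. Four lemmas

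**Lemma 9.** Let $G$ and $H$ be $t$-close. Suppose $G$ has a packing modulo $K$ that contains a circuit of weight two on each pair of terminals. If $|K|$ is large in terms of $n$ and $t$, then $H$ has a subdivided $K_n$ in which each path is the union of two of these circuits.

*Proof.* Choose a linear map $\beta:\mathbb F^E\to\mathbb F^t$ whose kernel cuts the common cycles out of the cycle space of $G$. Fix $A\subseteq K$ of size $n+t$. For $u\in A$ and $w\in K-A$, scale the circuit $P_{uw}$ to have value $\alpha_{uw}u-w$. Many terminals $w$ have the same list $(\alpha_{uw},\beta(P_{uw}))_{u\in A}$. Use a different such $w$ for each pair $u,v\in A$. The differences $P_{uw}-P_{vw}$ form a subdivided $K_{n+t}$ in $G$, all of whose cycles are cycles of $H$.

On this set, $H$ is the incidence representation of a graph modulo a subspace $Z$ of dimension at most $t$. Choose a vertex on which $Z$ is nonzero, and remove it by deleting one branch vertex together with its paths. This lowers the dimension of the part of $Z$ spanned by the remaining graph. After at most $t$ deletions, $G$ and $H$ agree. ∎

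**Lemma 10.** There are $n_0,t_0$ such that every admissible $H$ with a subdivided $K_{n_0}$ has the following property. For some $t\le t_0$ and some $\Delta$ of rank at most $t$, there is a patchwork $(G,V)$ with $G=H+\Delta$. Moreover, every union $X$ of at most $t+1$ bridges has $\lambda_H(X)\le6t+3$, and avoids more than $(6t+3)^2$ paths of a star in the clique.

*Proof.* Apply Theorem 8 with $f(t)=(6t+5)^2$, and then (C). The set $X$ has at most $3t+3$ attachments. This bounds $\lambda_G(X)$, and hence $\lambda_H(X)$.

Take a spanning star on $K'$. Let $x$ range over the combinations of its paths that meet $X$. If $\Delta x=0$, then $x$ is a cycle of $G$ modulo $V$, and so is its restriction $x|_X$. If also $\Delta(x|_X)=0$ and $x|_X$ has value zero in $G$, then $x|_X$ is a cycle of $H$. The star is independent in $H$, so this forces $x=0$. We have imposed at most $5t+3$ linear conditions, so at most $5t+3$ paths meet $X$. ∎

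For a patchwork $(G,V)$, let $\Gamma$ be the multigraph on $V$ with one edge for each bridge and each pair of its attachments. Vertex-disjoint edges belong to different bridges.

A *realization* of a subgraph assigns to each edge a circuit modulo $V$, in its bridge and with the same ends. These circuits must form a basis of the cycles in their union. A *thread* is a realized path. We identify it with the union of its circuits.

**Lemma 11.** Let $\Gamma'\subseteq\Gamma$ have at most two edges in each bridge. Every realization of a subgraph of $\Gamma'$ extends to $\Gamma'$.

*Proof.* Work in one bridge. Let $x$ be a circuit whose value involves the attachment $u$ but not the attachment $w$. Extend $x$ to an ear decomposition of the bridge [2], and take the first stage at which some cycle involves $w$. Let $e$ be an element added at that stage. Within that stage, $x$ and $e$ lie in a theta. All circuits of this theta other than $x$ involve $w$, and at most one of them omits $u$. So $x$ forms a theta with a circuit whose ends are $u$ and $w$.

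This shows that any one edge can be realized, and that a realization of one edge extends to a second. ∎

**Lemma 12.** Suppose $G|X$ has no coloops and has nullity at most $b$. Then $X$ is covered by $O(b)$ bridges and $O(b)$ threads, where each thread lies in a series class of $G|X$.

*Proof.* Take a basis of $X$ modulo $V$. Its fundamental circuits cover $X$. Their values are the columns of a frame matrix with no coloops and with nullity at most $b$. Every vertex used has degree at least two. Comparing the numbers of columns and vertices gives
$$\sum_v(\deg v-2)+\#\{\text{columns of weight less than }2\}\le2b.$$

Remove the columns of weight less than two, those at vertices of degree at least three, and one from each component that is a cycle. These $O(b)$ columns lie in $O(b)$ bridges. Remove also the remaining columns of those bridges; there are at most two in each.

What remains is a union of $O(b)$ disjoint paths. The columns of each path are in series, and their circuits meet no other fundamental circuit. So each path gives a thread inside one series class. ∎

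## 6. Proof of Theorem 1

Take $n_0,t_0$ from Lemma 10, with $n_0\ge6$, and put $j=2q^{t_0}+1$. Choose constants
$$n_1\ll n_2\ll s\ll\sigma\ll\rho\ll k,n,$$
each large in terms of $n_0$, $t_0$ and the preceding ones.

Let $M$ satisfy the hypotheses, and write $N=M/C\setminus D\cong M(K_n)$ with $C$ independent. Call the elements of $N$ *marked*. Call a subdivided clique marked if each of its paths contains a marked element. In every partition of $E(N)$ into two sets, one side is spanning. Hence:

> **(6)** If $C'\subseteq C$ and $\lambda_{M/C'}(X)\le c$, then $X$ or its complement has at most $c^2$ marked elements.

**Proposition 13.** For some $C'\subseteq C$ with $|C'|<\rho$, the matroid $M/C'$ has a subdivided $K_{n_0}$.

We first deduce Theorem 1. The matroid $H=M/C'$ is vertically $(k-\rho)$-connected. Apply Lemma 10 to it, and suppose that $G$ has rank greater than $t$ modulo $V$. Then deleting some union $X$ of at most $t+1$ bridges lowers the rank of $G$ by more than $t$. So $E(H)-X$ does not span $H$. By connectivity $X$ spans $H$, and therefore
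$$r_H(E(H)-X)=\lambda_H(X)\le6t+3.$$
This is impossible, because $E(H)-X$ contains more than $6t+3$ paths of a star.

So $G$ has a basis modulo $V$ of size at most $t$. Factoring out this basis gives a frame matrix, since $(G,V)$ is coupled. Restoring $C'$ as zero columns shows that $M$ is $(\rho+2t_0)$-close to a matroid represented by a frame matrix. This proves Theorem 1.

*Proof of Proposition 13.* Suppose the proposition is false. Choose a minimal $C_0\subseteq C$ such that $M/C_0$ has a marked subdivided $K_{n_1}$, and let $X_0$ be the element set of this clique. Such a set exists, since $C$ itself qualifies. We shall find a smaller one.

**Step 1: undoing contractions.** For $i=0,\dots,j$, we construct decreasing sets $C_i$ and marked subdivided cliques $X_i$ in $M/C_i$, each of order at least $n_0$.

Let $\mathcal C_i$ be the space of cycles of $M$ in $X_i\cup C_i$. It is isomorphic to the cycle space of the clique. Each element defines a coordinate functional on it, and the functionals along one path are proportional. Suppose the functional of some $c\in C_i$ is zero or is proportional to that of a path. Then remove $c$ from $C_i$, and in the second case add it to that path. We may thus assume that no such $c$ remains.

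By assumption $|C_i|\ge\rho$, so vertical connectivity gives $\kappa_M(C_i,E(N))\ge\rho$. Partition $C_i$ into at most $q^{n_1^2}$ classes with equal functionals. In the minor given by (B), the spans of $C_i$ and $E(N)$ meet in dimension at least $\rho$. This intersection has a large projection onto some class $\Sigma_i$, and so
$$\kappa_{M/(C_i-\Sigma_i)}(\Sigma_i,E(N))\ge\rho\,q^{-n_1^2}.\tag{7}$$
Let $\phi_i$ be the functional of this class.

If $\phi_i$ is a combination of the functionals of two paths, delete the ends of those paths from the clique. Such a pair is unique, since any four path functionals are independent.

Undoing the contraction of $\Sigma_i$ replaces the cycle space of the clique by the kernel of $\phi_i$. Lemma 9, with $t=1$, gives a marked subdivided clique $X_{i+1}\subseteq X_i$ in $M/C_{i+1}$, where $C_{i+1}=C_i-\Sigma_i$. We have $\mathcal C_{i+1}\subseteq\ker\phi_i$.

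**Step 2: threads inside $C_0$.** Apply Lemma 10 to $H=M/C_j$, obtaining $G=H+\Delta$, $V$ and $\Gamma$. Let $\mathcal D_i$ consist of those members of $\mathcal C_i$ whose restrictions to $E(H)$ are killed by $\Delta$. These restrictions are cycles of $G$.

We claim that, for some $i<j$, the functional $\phi_i$ on $\mathcal D_i$ is neither zero nor a multiple of the coordinate of an element of $X_i$. Otherwise, for every $i<j$, we can write
$$\phi_i=a_i+\alpha_ie_i\quad\text{on }\mathcal C_i,$$
where $e_i$ is the coordinate of an element of $X_i$, and $a_i$ is one of the at most $q^{t_0}$ functionals that factor through $\Delta$.

Choose $i<i'<i''$ with the same functional $a$. On $\mathcal C_{i'}$ we have $a=-\alpha_ie_i$, so $\phi_{i'}=\alpha_{i'}e_{i'}-\alpha_ie_i$. Thus $\phi_{i'}$ is a combination of two path functionals, and both paths were deleted in Step 1. Hence $a=0$ on $\mathcal C_{i''}$. Then $\phi_{i''}$ is a multiple of one path functional, which was excluded. This proves the claim.

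Fix such an $i$ and put $\Sigma=\Sigma_i$. Let $X$ be the union of the supports of $\mathcal D_i$ in $E(H)$. Then $\Sigma\subseteq X$, and $G|X$ has no coloops and has nullity at most $n_1^2+t_0$. By the claim, every series class that meets $\Sigma$ avoids $X_i$, and so lies in $C_0-C_j$. Lemma 12 gives:

> **(8)** $\Sigma$ is covered by $O(n_1^2+t_0)$ bridges and threads, where each thread lies in $C_0-C_j$.

**Step 3: a clique minor in $\Gamma$.** Work in $G$ modulo $V$. Choose a basis $B_0$ of $C-C_j$, and extend it by $B_1\subseteq E(N)$ to a basis of $(C-C_j)\cup E(N)$.

We have $|B_1|\le t$. Otherwise, deleting the marked elements of at most $t+1$ bridges would lower the rank of $E(N)$ in $G/(C-C_j)$ by more than $t$. These bridges would then contain a cocircuit of $N$, which has at least $n-1$ elements. This contradicts Lemma 10 and (6).

The fundamental circuits of weight two give edges of $\Gamma$. Consider the components formed by the edges that come from $C-C_j$. Contracting $(C-C_j)\cup B_1$ turns each component into one basis vector or into zero. The marked elements become the columns of a frame matrix that is $2t$-close to $N$.

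This matrix has $O(n)$ nonzero rows, and $O(1)$ columns supported on any given pair of rows. So marked elements join $\Omega(n^2)$ distinct pairs among $O(n)$ components.

By Mader's theorem, $\Gamma$ contains as many disjoint trees as we need, with a *joining edge* between every two. All edges of these trees and all joining edges come from fundamental circuits of $B_0\cup B_1$. The joining edges come from the fundamental circuits of marked elements. Choose a root in each tree.

**Step 4: linking a thread to the trees.** There are $\sigma$ disjoint paths from the attachments of the bridges meeting $\Sigma$ to the roots. Suppose not, and take a separator of size less than $\sigma$. Let $A$ be the union of the bridges that meet $\Sigma$ or have an attachment reachable from those attachments while avoiding the separator. Then $\lambda_H(A)\le c:=\sigma+3t$. The joining edges between trees that avoid the separator lie outside $A$. By (6), $A$ has at most $c^2$ marked elements. Hence $\kappa_H(\Sigma,E(N))\le c+c^2$, contradicting (7).

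By (8), the attachments of the bridges of some thread in $C_0-C_j$ have $s$ disjoint paths to the roots. Take a shortest initial segment of this thread with the same property, and let $Y$ be the set of attachments of its bridges. Choose a maximum family of disjoint paths from $Y$ to the roots, using as few edges outside the trees as possible. It has between $s$ and $s+3$ members.

Call a tree *unused* if no path ends at its root. An unused tree meets neither $Y$ nor the paths. Otherwise, walk from its root to the first such vertex. This gives either an additional path or a rerouting with fewer edges outside the trees.

Take the union of the paths, the trees and the joining edges, and contract each unused tree to a vertex. Each of $s$ paths, together with its own tree and a separate unused tree, forms a connected set. Every vertex lies in at most two of these sets. By Menger's theorem, there are at least $s/2$ disjoint paths from $Y$ to distinct unused trees. We take them with no interior vertex in $Y$ or in an unused tree.

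If one of these paths starts off the thread segment, extend it to the segment by an edge in one of the segment's bridges. At most three paths then start at any one vertex. So at least $s/6$ of the extended paths are disjoint.

**Step 5: a smaller contraction set.** By deleting edges, cut the segment into $n_2$ subpaths, each containing the starts of at least $n_2-1$ of these paths. For each pair of subpaths, connect one path from each through their unused trees and the joining edge. This gives disjoint *connecting paths*, one for each pair of subpaths.

The union of the subpaths and the connecting paths has at most two edges in each bridge. Realize it by Lemma 11. Keep the thread's circuits on the subpaths, and keep the fundamental circuits on all edges incident with unused trees. These prescriptions are compatible, because the unused trees avoid $Y$.

Let $\Sigma'$ be the union of the circuits on the subpaths. It is a proper subset of $C_0-C_j$, since we deleted edges of the thread. In $G/\Sigma'$, each subpath becomes one terminal. Combining the circuits along each connecting path gives a packing with a circuit of weight two on every pair of these terminals. Each such circuit contains the marked element of its joining edge, because that element lies in no other fundamental circuit.

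By Lemma 9, $H/\Sigma'=M/(C_j\cup\Sigma')$ has a marked subdivided $K_{n_1}$. This contradicts the minimality of $C_0$. ∎

## 7. Consequences

*Proof of Corollary 2.* Matroids with fewer than $2k$ elements are covered by taking $t\ge2k$. A larger $k$-connected matroid has girth and cogirth at least $k$. By (D), either $M$ or $M^*$ has an $M(K_n)$-minor. Both are vertically $k$-connected. Both are admissible after increasing $m$, because $\mathrm{PG}(m-1,p)^*$ is a minor of a larger projective geometry over the prime field. Now apply Theorem 1. ∎

*Proof of Theorem 3.* Take $k,n,t$ from Theorem 1. Let $M$ be admissible of rank $r\ge1$, and suppose first that it is vertically $k$-connected.

We claim that there is a set of $O(r)$ vectors such that every vector in the span of $M$ is a combination of at most $s=(t+2)\operatorname{cr}(M)$ of them. If $M$ has no $M(K_n)$-minor, take one vector from each point and use (A). Otherwise $M$ is generated by $A+\Delta$, where $A$ is a frame matrix and $\Delta$ has rank at most $t$. The matrix $A$ has at most $2(r+t)$ nonzero rows. Take their unit vectors, together with a basis of the column space of $\Delta$.

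If $s\le r$, counting combinations gives $q^r\le(O(r)/s)^s$. Hence in all cases $r\le c_0\operatorname{cr}(M)$ for a constant $c_0$.

We now prove by induction on the rank that every admissible $M$ of positive rank satisfies
$$r(M)\le(c_0+k)\operatorname{cr}(M)-k.$$
The induction follows the treatment of 2- and 3-sums in [1]. The vertically $k$-connected case holds by the preceding bound. Otherwise there is a partition $(X,Y)$ with neither side spanning and with $\lambda(X)<k$. Then $M/X$ and $M/Y$ have positive rank, and
$$r(M)=r(M/X)+r(M/Y)+\lambda(X).$$
The span of $M$ maps onto the direct sum of the spans of $M/X$ and $M/Y$, and each element maps into one summand. Therefore
$$\operatorname{cr}(M)\ge\operatorname{cr}(M/X)+\operatorname{cr}(M/Y).$$
Adding the two inductive bounds completes the induction.

A proper minor-closed class of binary matroids omits some projective geometry. Its members therefore satisfy $\mu\le\eta\le r\le c\mu$, where the first two inequalities are from [1]. Conversely, $\mathrm{PG}(r-1,2)$ has $\mu=1$ and $\eta\ge r/2$. ∎
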